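\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\AC}{\ensuremath{\mathsf{AC}^0}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Str}{\mathsf{Str}}
\newcommand{\tp}{\mathsf{tp}}
\newcommand{\base}{\mathsf{base}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\tow}{\mathsf{tow}}
\newcommand{\PCSP}{\mathrm{PCSP}}
\newcommand{\heq}{\rightleftarrows}

\begin{document}

\title{Homomorphism Interpolation for Constant-Depth Circuits and Promise Constraint Satisfaction}
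\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rossman's original proof of the finite homomorphism preservation theorem also gives an interpolation theorem: if a first-order sentence lies between two homomorphism-closed classes of finite structures, then so does a union of conjunctive queries. That proof does not apply to circuits. The later proof through circuit lower bounds needs a class that is decided on every input, and so does not give interpolation. We prove the interpolation theorem for non-uniform \AC, using a new switching lemma for conjunctive queries. It follows that a promise constraint satisfaction problem is in \AC\ if and only if it is solvable in first-order logic. The theorem extends to classes closed under homomorphic equivalence and to circuits with an arbitrary threshold gate on top. The queries we obtain are bounded in size by a tower of exponentials whose height is linear in the depth of the circuit, and we show that linear height is necessary.
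\end{abstract}

\section{Introduction}

Let $\U$ and $\D$ be disjoint classes of finite relational structures. A \emph{separator} for $\U,\D$ is a test that accepts all structures in $\U$ and rejects all structures in $\D$. On other inputs it may answer arbitrarily. In many applications $\U$ is closed under homomorphisms and $\D$ under inverse homomorphisms. The \emph{promise constraint satisfaction problem} $\PCSP(A,B)$, for instance, asks to tell the structures that do not map to $B$ from those that map to $A$~\cite{BG,BBKO}. Approximate graph colouring is the best known case. In databases, one may have Boolean Datalog queries $q_1\subseteq q_2$ and look for an easily evaluated query between them. Such an \emph{interpolant} separates the models of $q_1$ from the non-models of $q_2$.

The simplest separators are unions of conjunctive queries, which search the input for one of finitely many patterns. Rossman's proof of the finite homomorphism preservation theorem~\cite{Ros08} shows that, for classes as above, they can do everything that first-order logic (FO) can do. Mottet~\cite{Mottet} characterized the promise CSPs solvable in FO by finite duality.

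The computational counterpart of FO is the class \AC\ of problems with circuits of constant depth and polynomial size. These circuits can do considerably more than FO sentences. They can count approximately, use arbitrary relations on the names of elements, and change with the input size. For finite CSPs without a promise none of this helps, since Larose and Tesson~\cite{LT} showed that every such CSP is FO-definable or hard for logarithmic space. To our knowledge it has remained open whether it helps for promise CSPs and, more generally, whether the interpolation theorem holds for \AC.

We settle both questions. An \emph{$\ell$-CQ} is a conjunctive query with at most $\ell$ quantified variables.

\begin{theorem}\label{thm:main}
Fix a signature. For all $c,d\geq 1$ there is a number $\ell$, bounded by a tower of exponentials of height $O(d)$ with $c$ on top, with the following property. Let $\U,\D$ be closed under homomorphic equivalence, and suppose that for infinitely many $n$ some circuit of depth at most $d$ and size at most $n^c$ separates them on $n$-element structures. Then a Boolean combination of $\ell$-CQs separates $\U,\D$. If $\U$ is closed under homomorphisms, the combination can be chosen positive, and is then equivalent to a union of conjunctive queries.
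\end{theorem}

There is an established way to connect homomorphism-closed classes with circuits~\cite{Ros17}. One takes a minimal core in the class and reduces a subgraph isomorphism problem to membership, sending the negative instances to structures strictly below that core. This needs the circuit to reject whatever is not in the class, which a separator need not do.

\begin{example}
Let $\U$ consist of the graphs that are not $3$-colourable and $\D$ of the bipartite graphs. Every proper subgraph of $K_4$ is outside $\U$. But deleting one edge from $K_4$, or from any other loopless graph in $\U$, never produces a graph in $\D$. Strictly below $K_4$ lie all odd cycles, and these belong to neither class. A separating circuit may accept an odd cycle, reject an isomorphic copy of it, and change its answer again when an isolated vertex is added.\qed
\end{example}

We therefore simplify the circuit itself, and only ever change its input up to homomorphic equivalence, so that the promise is kept. Two known ideas are combined.
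\begin{description}
\item[(expand)] Attaching fresh copies of small patterns that already occur in a structure preserves its homomorphism type and gives control over existential quantifiers. Expansions of this kind are central to~\cite{Ros08}.
\item[(switch)] After a suitable random substitution, a large disjunction of simple functions is again simple. This removes the layers of a circuit one at a time~\cite{FSS,Ajtai,Hastad}.
\end{description}
For us, a function is simple if it depends only on small conjunctive queries with boundedly many parameters. In a warm-up section we use (expand) to replace an arbitrary witness for a quantifier by one that depends on few parameters. A gate, unlike a quantifier, ranges over an arbitrary set of tuples and may never inspect the replacement. We overcome this by blowing up the expanded structure at random, with weights that make each new element of the replacement polynomially more frequent than the element it replaces.

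We then extend Theorem~\ref{thm:main} to circuits with a threshold gate on top, and show that its tower cannot have height $o(d)$. Finally, we classify the promise CSPs in \AC.

\begin{theorem}\label{thm:pcsp}
Let $A,B$ be finite structures with $A\to B$. The following are equivalent:
\begin{enumerate}
\item $\PCSP(A,B)$ is solvable in non-uniform \AC;
\item $\PCSP(A,B)$ is solvable by an FO sentence;
\item there is $\ell$ such that a structure maps to $B$ whenever all its substructures with at most $\ell$ elements map to $A$;
\item there is a finite structure $C$ with finite duality such that $A\to C\to B$.
\end{enumerate}
\end{theorem}

The new part is that (1) implies the other conditions. The characterization of (2) is due to Mottet~\cite{Mottet}.

\subparagraph*{Related Work.}
Rossman has given three proofs of the finite homomorphism preservation theorem. The first~\cite{Ros08} shows that structures satisfying the same existential-positive sentences of high enough quantifier rank are homomorphically equivalent to finite structures that FO sentences of a given rank cannot distinguish. Theorem~\ref{thm:main} is the counterpart of this result for circuits. The second proof~\cite{Ros17} uses \AC\ lower bounds and increases the quantifier rank only polynomially, and the third~\cite{Ros25} preserves the rank. These two concern a single homomorphism-closed class. We claim no novelty for that case, in which $\D$ is the complement of $\U$. The FO-definable finite CSPs were characterized by Atserias~\cite{Atserias} and by Larose, Loten and Tardif~\cite{LLT}. Dorochko and Wrona~\cite{DW} recently extended the dichotomy of~\cite{LT} to many infinite templates, again without a promise.

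Our substitutions identify input variables, as do the random projections of~\cite{HRST}. The probability estimate is an encoding argument in the style of Razborov~\cite{Razborov}, and its use of a minimal modification resembles the minimum fragments of Park and Pham~\cite{PP}. The proof of Theorem~\ref{thm:main} does not rely on any earlier preservation theorem or circuit lower bound.

\section{Preliminaries}

Fix a finite nonempty signature $\sigma$ of relation symbols with arities between $1$ and $\rho$. Constants hidden in $O(\cdot)$ may depend on $\sigma$. A \emph{structure} consists of a finite nonempty domain and a set of \emph{facts} $R(\bar a)$. We write $\Str(V)$ for the set of structures with domain $V$, and $[n]$ for $\{1,\dots,n\}$. Two elements are \emph{adjacent} if they occur in a common fact. Paths and connectedness refer to this relation.

We write $A\to B$ if there is a homomorphism from $A$ to $B$, and $A\heq B$ if $A$ and $B$ are \emph{homomorphically equivalent}, that is, $A\to B$ and $B\to A$. A class $\U$ is \emph{closed under homomorphisms} if $A\in\U$ and $A\to B$ imply $B\in\U$. Disjoint union is denoted by $\sqcup$.

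A \emph{conjunctive query} (CQ) is an existentially quantified, possibly empty, conjunction of relational atoms. Equality is not allowed. A CQ \emph{with parameters from} a set $Q$ has elements of $Q$ in place of its free variables. If $Q$ is contained in the domains of $A$ and $B$, then $A\equiv^Q_\ell B$ means that $A$ and $B$ satisfy the same $\ell$-CQs with parameters from $Q$. We omit $Q$ when it is empty. The following standard observation tells us what has to be proved.

\begin{lemma}\label{lem:char}
Classes $\U,\D$ are separated by a Boolean combination of $\ell$-CQs iff there are no $X\in\U$ and $Y\in\D$ with $X\equiv_\ell Y$. If this holds and $\U$ is closed under homomorphisms, then the combination can be chosen positive.
\end{lemma}
\begin{proof}
Up to equivalence there are finitely many $\ell$-CQs without free variables. So the Boolean combinations of them define exactly the unions of $\equiv_\ell$-classes, which gives the first statement.

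For the second, let $\theta_X$ be the conjunction of the $\ell$-CQs true in $X$. The disjunction of the finitely many $\theta_X$ with $X\in\U$ holds throughout $\U$. Suppose $Y\in\D$ satisfies $\theta_X$ for some $X\in\U$. A CQ true in $X\sqcup Y$ splits into two parts with no common variable, one true in $X$ and one true in $Y$. Hence $X\sqcup Y\equiv_\ell Y$. This is a contradiction, as $X\sqcup Y\in\U$.
\end{proof}

A \emph{circuit} on $\Str([n])$ is built from AND and OR gates of unbounded fan-in. Its input nodes test the presence or the absence of a fact. The \emph{size} is the number of nodes. The \emph{depth} of a node is the greatest length of a path to it from an input node, and the depth of the circuit is the greatest depth of a node. We assume neither uniformity nor invariance under isomorphism.

Given $t\geq1$, the \emph{type} $\tp(A,\bar a)$ of a $t$-tuple $\bar a$ is the set of CQs $\exists y_1\dots\exists y_t\,\varphi(x_1,\dots,x_t,y_1,\dots,y_t)$ that hold of $\bar a$ in $A$. Here we identify $\varphi$ with its set of atoms. Put
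\begin{equation}\label{eq:s}
\beta=2^{|\sigma|(2t)^\rho},\qquad s=t(\beta+1).
\end{equation}
There are at most $\beta$ such CQs and at most $2^\beta$ types. We use three facts about types.
\begin{description}
\item[(T1)] If $h:A\to B$ is a homomorphism, then $\tp(A,\bar a)\subseteq\tp(B,h(\bar a))$.
\item[(T2)] For every $\bar a$ in $A$ there is an induced substructure $P$ of $A$ with at most $s$ elements that contains $\bar a$ and satisfies $\tp(P,\bar a)=\tp(A,\bar a)$. Indeed, add to $\bar a$ the $t$ witnesses of each CQ in its type.
\item[(T3)] Let $\lambda$ map a finite set $V$ onto the domain of $A$. The \emph{blow-up} $\lambda^*A\in\Str(V)$ has the fact $R(\bar v)$ iff $A$ has the fact $R(\lambda(\bar v))$. Then $\lambda^*A\heq A$ and $\tp(\lambda^*A,\bar v)=\tp(A,\lambda(\bar v))$. This holds because every witness has a preimage and CQs contain no equalities.
\end{description}

\section{Warm-Up: One Block of Quantifiers}\label{sec:warmup}

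In this section we define an expansion $A^+$ of a structure $A$ and show how it simplifies an existential quantifier block. Fix $t,k\geq1$, let $s$ be as in~\eqref{eq:s}, and let $W=[m]$. The number $k$ only provides spare copies, which are needed in Section~\ref{sec:circuits}.

\begin{definition}
Let $G$ be a structure with at most $s$ elements. Its elements in $W$ form its \emph{base}, and its other elements form its \emph{interior}. We call $G$ a \emph{gadget} if the interior is nonempty and connected by paths inside the interior, every fact contains an interior element, and every base element occurs in a fact. Two gadgets with the same base are \emph{copies} of each other if some isomorphism between them fixes the base pointwise.
\end{definition}

Choose a set $\G$ containing exactly $2kt$ copies of each gadget, such that all interiors are pairwise disjoint. Let $\Lambda$ be the union of $W$ and these interiors. Its elements are called \emph{labels}. A base has at most $s-1$ elements, and the number of gadgets in $\G$ with a given base is bounded independently of $m$. Therefore
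\begin{equation}\label{eq:labels}
|\Lambda|\leq m^s\quad\text{for all sufficiently large }m.
\end{equation}

A gadget $G$ is \emph{active} in $A\in\Str(W)$ if there is a homomorphism $G\to A$ fixing its base pointwise. This condition is an $s$-CQ with parameters from the base. The \emph{expansion} $A^+\in\Str(\Lambda)$ has the facts of $A$ and the facts of all gadgets in $\G$ that are active in $A$. Note that its domain does not depend on $A$.

For $a\in W$ put $\base(a)=\{a\}$. For $a$ in the interior of $G\in\G$ let $\base(a)$ be the base of $G$. Given $Q\subseteq W$, a label $a$ is \emph{anchored in $Q$} if $\base(a)\subseteq Q$, and \emph{loose} otherwise. A tuple is anchored if all its entries are. The expansion has the following properties.
\begin{description}
\item[(E1)] There is a homomorphism $A^+\to A$ fixing $W$ pointwise, so $A^+\heq A$. To obtain it, combine the homomorphisms of the active gadgets and map the other interiors arbitrarily.
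\item[(E2)] If a fact of $A^+$ contains an interior element of $G\in\G$, then $G$ is active and the fact belongs to $G$.
\item[(E3)] If a fact of $A^+$ contains a loose label, then all its anchored labels are in $Q$. This follows from (E2), since an anchored label outside $Q$ is interior to a gadget all of whose elements are anchored.
\end{description}

The type of an anchored tuple depends on little information about $A$.

\begin{lemma}\label{lem:anchored}
Let $A,B\in\Str(W)$ with $A\equiv^Q_s B$, and let $\bar a\in\Lambda^t$ be anchored in $Q$. Then $\tp(A^+,\bar a)=\tp(B^+,\bar a)$.
\end{lemma}
\begin{proof}
Take a CQ in $\tp(A^+,\bar a)$, fix witnesses for it, and let $H$ be the set of facts to which its atoms are mapped. Let $H_0$ consist of those facts in $H$ that contain only loose labels and elements of $Q$. Reading the loose witnesses as quantified variables turns $H_0$ into a $t$-CQ with parameters from $Q$. It holds in $A$ by (E1), and hence in $B$. So there is a map $h$ that sends the loose witnesses into $W$, fixes all anchored labels, and maps $H_0$ to facts of $B$.

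A fact in $H\setminus H_0$ contains an anchored label outside $Q$. By (E2) it belongs to a gadget that is active in $A$ and has its base in $Q$. As $A\equiv_s^Q B$, this gadget is active in $B$. So the fact holds in $B^+$, and $h$ fixes it. Thus $h$ maps all of $H$ to facts of $B^+$ and fixes $\bar a$, and the CQ belongs to $\tp(B^+,\bar a)$. The other inclusion is symmetric.
\end{proof}

Next we show that every tuple can be replaced by an anchored one of the same type, while avoiding a small set of forbidden labels.

\begin{lemma}\label{lem:replace}
Let $A\in\Str(W)$, $Q\subseteq W$, $\bar a\in\Lambda^t$, and $N\subseteq\Lambda$ with $|N|\leq2(k-1)t$. There is a tuple $\bar a'$ anchored in $Q$ such that $\tp(A^+,\bar a')=\tp(A^+,\bar a)$, $a_i'=a_i$ if $a_i$ is anchored, and $a_i'\notin N$ if $a_i$ is loose.
\end{lemma}
\begin{proof}
Let $P$ be the substructure of $A^+$ given by (T2) for $\bar a$. Restrict the adjacency relation of $P$ to its loose elements, and consider those connected components $C$ that contain an entry of $\bar a$. There are at most $t$ of them.

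By (E3), a fact of $P$ that meets $C$ lies inside $C\cup Q$. Let $G_C$ be the structure formed by $C$, these facts, and the elements of $Q$ occurring in them. After renaming $C$ apart from $W$, it is a gadget with interior $C$ and base contained in $Q$. It is active in $A$ by (E1).

For each $C$ in turn, choose a copy $G'_C\in\G$ of $G_C$ that has not been chosen before and whose interior contains no element of $N$ and no entry of $\bar a$. These requirements exclude at most $(t-1)+2(k-1)t+t<2kt$ copies, so the choice is possible. Let $\iota:P\to A^+$ map each $C$ to the interior of $G'_C$ along the isomorphism, and fix all other elements. A fact of $P$ either belongs to some $G_C$, and is then mapped to a fact of the active gadget $G'_C$, or is fixed. So $\iota$ is a homomorphism. Put $\bar a'=\iota(\bar a)$. This tuple is anchored and satisfies the two conditions on its entries.

Conversely, let $\eta:A^+\to A^+$ map the interior of each $G'_C$ back to $C$, and fix all other labels. By (E2), every fact that contains an interior element of $G'_C$ is mapped to a fact of $G_C$, and all remaining facts are fixed. So $\eta$ is a homomorphism. We have $\eta(\bar a')=\bar a$, because no anchored entry of $\bar a$ is interior to a chosen copy. By (T2) and (T1),
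\[
\tp(A^+,\bar a)=\tp(P,\bar a)\subseteq\tp(A^+,\bar a')\subseteq\tp(A^+,\bar a).\qedhere
\]
\end{proof}

We call the tuple constructed in this proof a \emph{replacement} of $\bar a$.

\begin{corollary}\label{cor:block}
Let $\psi(\bar x,\bar z)$ be a Boolean combination of $t$-CQs, where $\bar x\bar z$ has length $t$. If $\bar a$ is anchored in $Q$ and $A\equiv^Q_s B$, then $\exists\bar z\,\psi(\bar a,\bar z)$ holds in $A^+$ iff it holds in $B^+$.
\end{corollary}
\begin{proof}
If $A^+\models\psi(\bar a,\bar b)$, then a replacement of $\bar a\bar b$ has the form $\bar a\bar b'$ and satisfies $\psi$ in $A^+$. By Lemma~\ref{lem:anchored} it satisfies $\psi$ in $B^+$.
\end{proof}

\section{Separators from Constant-Depth Circuits}\label{sec:circuits}

We need a version of Corollary~\ref{cor:block} in which the quantifier block is replaced by an arbitrary disjunction.

\begin{definition}
A function $f:\Str(V)\to\{0,1\}$ is \emph{$t$-local} if there is $Q\subseteq V$ with $|Q|\leq t$ such that $A\equiv_t^Q B$ implies $f(A)=f(B)$.
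\end{definition}

The input nodes of a circuit are $\rho$-local, and the negation of a $t$-local function is $t$-local. A local function can depend on all facts of its input, since the quantifiers of a CQ range over the whole domain.

\subsection{The Switching Lemma}

\begin{lemma}\label{lem:switch}
For all $t,c\geq1$ there are integers $\alpha$ and $t'$ such that the following holds for all sufficiently large $n$ and $m=\lfloor n^{1/\alpha}\rfloor$. Let $\mathcal F$ be a set of at most $n^c$ functions on $\Str([n])$, each a disjunction of $t$-local functions. Then there is a map $\Phi:\Str([m])\to\Str([n])$ such that $\Phi(A)\heq A$ for all $A$, and $F\circ\Phi$ is $t'$-local for all $F\in\mathcal F$.
\end{lemma}

The proof takes up this subsection. With $\beta$ and $s$ as in~\eqref{eq:s}, define in this order
\begin{equation}\label{eq:params}
\begin{gathered}
g=2ts+2,\qquad w_j=g(s+1)^{s-j}\quad(0\leq j\leq s),\\
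\alpha=sw_0+s+1,\qquad k=2\alpha c+1,\qquad t'=kts.
\end{gathered}
\end{equation}
The $w_j$ decrease with $j$, and $w_j-sw_{j+1}=w_{j+1}\geq g$ for $j<s$. We use the construction of Section~\ref{sec:warmup} with these $t,k$ and $W=[m]$.

The structure $\Phi(A)$ will be a random blow-up of $A^+$. We assign a cost to each label, and cheaper labels will have more preimages. Replacement has to lower the cost of every entry that it changes. Counting base elements does not achieve this.

\begin{example}
Let $Q=\{u_1,u_2,u_3\}$ and $z\in W\setminus Q$. For $i=1,2,3$, let $a_i$ be the only interior element of an active gadget with the facts $E(a_i,u_i)$ and $E(a_i,z)$. Suppose the component $C$ in Lemma~\ref{lem:replace} is $\{a_1,a_2,a_3,z\}$. Then $\base(a_1)=\{u_1,z\}$, whereas $\base(a'_1)=\{u_1,u_2,u_3\}$ is larger. However, $a_1$ is adjacent to the base element $z$ that disappears, while the new base elements $u_2,u_3$ are three steps away from $a_1'$.\qed
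\end{example}

Accordingly, base elements are weighted by their distance. For $a\in W$ let $\dist(a,a)=0$. For $a$ interior to $G\in\G$ and $b\in\base(a)$, let $\dist(a,b)$ be the least length of a path in $G$ from $a$ to $b$ all of whose elements except $b$ are interior. Such a path exists by the definition of a gadget, and $1\leq\dist(a,b)<s$. Put
\[
\cost(a)=\sum_{b\in\base(a)}w_{\dist(a,b)}.
\]

\begin{lemma}\label{lem:cost}
If $\bar a'$ is a replacement of $\bar a$ and $a_i$ is loose, then $\cost(a'_i)\leq\cost(a_i)-g$.
\end{lemma}
\begin{proof}
Write $a=a_i$ and $a'=a'_i$, and let $C$ be the component of $a$ in the proof of Lemma~\ref{lem:replace}. Since $a$ is loose, we can choose $z\in\base(a)\setminus Q$ with $j=\dist(a,z)$ minimal. We first show that for all $b\in\base(a')$,
\begin{equation}\label{eq:near}
\dist(a',b)\leq j\quad\Longrightarrow\quad b\in\base(a)\ \text{ and }\ \dist(a,b)\leq\dist(a',b).
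\end{equation}
Let $r=\dist(a',b)\leq j$. Then $j\geq1$, so $a$ is interior to some $G\in\G$. A shortest path from $a'$ to $b$ through the interior of $G'_C$ corresponds to a path $a=x_0,x_1,\dots,x_r=b$ in $A^+$ with $x_0,\dots,x_{r-1}\in C$. Let $x_e$ be its first element that is not interior to $G$. There is one, as $b\in W$. By (E2), $x_0,\dots,x_e$ is a path in $G$, so $x_e\in\base(a)$ and $\dist(a,x_e)\leq e$. If $e<r$, then $x_e$ is loose, hence not in $Q$, and $\dist(a,x_e)<j$. This contradicts the choice of $z$. So $e=r$, which proves~\eqref{eq:near}.

The elements $b$ covered by~\eqref{eq:near} lie in $Q$ and so differ from $z$. Together they therefore contribute at most $\cost(a)-w_j$ to $\cost(a')$. Each of the at most $s$ other elements of $\base(a')$ contributes at most $w_{j+1}$. Hence $\cost(a')\leq\cost(a)-w_j+sw_{j+1}\leq\cost(a)-g$.
\end{proof}

\noindent\emph{The random labelling.}
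Choose $\lambda:[n]\to\Lambda$ by picking the labels $\lambda(v)$ independently, with
\[
\Pr[\lambda(v)=a]=\frac{m^{-\cost(a)}}{Z},\qquad Z=\sum_{b\in\Lambda}m^{-\cost(b)}.
\]
We have $Z\leq m^s$ by~\eqref{eq:labels}, and $\cost(a)\leq sw_0$. So each label has probability at least $m^{1-\alpha}$. As $n\geq m^\alpha$,
\begin{equation}\label{eq:onto}
\Pr[\lambda\text{ is not surjective}]\leq m^s\exp(-m).
\end{equation}
For surjective $\lambda$ put $\Phi_\lambda(A)=\lambda^*(A^+)$. Then $\Phi_\lambda(A)\heq A$ by (T3) and (E1).

Now fix $F\in\mathcal F$. A \emph{term} is a pair $(\bar v,q)$ of a tuple $\bar v$ of $t$ distinct elements of $[n]$ and a type $q$. It holds in $B\in\Str([n])$ if $\tp(B,\bar v)=q$. A $t$-local function is determined by the type of one such tuple, and so is a disjunction of terms. Hence $F$ is a disjunction of terms, and we fix such a representation. Say that $\lambda$ \emph{hits} $(q,\bar a)$ if $F$ has a term $(\bar v,q)$ with $\lambda(\bar v)=\bar a$. For surjective $\lambda$, (T3) gives
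\begin{equation}\label{eq:hit}
F(\Phi_\lambda(A))=1\quad\text{iff}\quad\lambda\text{ hits }(\tp(A^+,\bar a),\bar a)\text{ for some }\bar a\in\Lambda^t.
\end{equation}

There are too many structures $A$ for a union bound. The next definition gives short certificates for the failure of locality that do not mention any structure.

\begin{definition}
A \emph{step} is a triple $(q,\bar a,\bar a')$ of a type and two tuples in $\Lambda^t$. A sequence of $k$ steps is a \emph{descent} if for each of its steps $(q,\bar a,\bar a')$ and each $i$ with $a_i\neq a'_i$:
\begin{description}
\item[(cheap)] $\cost(a'_i)\leq\cost(a_i)-g$;
\item[(fresh)] neither $a_i$ nor $a'_i$ occurs in an earlier step.
\end{description}
A labelling \emph{follows} the step $(q,\bar a,\bar a')$ if it hits $(q,\bar a)$ and does not hit $(q,\bar a')$. It follows a descent if it follows all its steps.
\end{definition}

\begin{claim}\label{cl:descent}
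If $\lambda$ is surjective and $F\circ\Phi_\lambda$ is not $t'$-local, then $\lambda$ follows a descent.
\end{claim}
\begin{proof}
Call $Q\subseteq W$ \emph{sufficient} if, for every $A$ with $F(\Phi_\lambda(A))=1$, the tuple $\bar a$ in~\eqref{eq:hit} can be chosen anchored in $Q$. In that case $A\equiv^Q_sB$ implies $F(\Phi_\lambda(A))=F(\Phi_\lambda(B))$, by Lemma~\ref{lem:anchored}. Since $s\leq t'$, no set with at most $t'=kts$ elements is sufficient.

We construct the steps one by one, together with sets $Q_j\subseteq W$ such that $|Q_j|\leq jts$ and all labels in the first $j$ steps are anchored in $Q_j$. Let $Q_0=\emptyset$, and let $1\leq j\leq k$. As $Q_{j-1}$ is not sufficient, there is $A$ for which~\eqref{eq:hit} is witnessed by some tuple $\bar a$, but by no tuple anchored in $Q_{j-1}$. Put $q=\tp(A^+,\bar a)$. Let $N$ be the set of the at most $2(j-1)t$ labels in earlier steps. Let $\bar a'$ be a replacement of $\bar a$ for $A$, $Q_{j-1}$ and $N$. The $j$-th step is $(q,\bar a,\bar a')$.

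The labelling hits $(q,\bar a)$. It does not hit $(q,\bar a')$, because $\bar a'$ is anchored in $Q_{j-1}$ and has type $q$ in $A^+$. If $a_i\neq a'_i$, then $a_i$ is loose, so (cheap) holds by Lemma~\ref{lem:cost}. Moreover $a_i\notin N$, since all labels in $N$ are anchored, and $a'_i\notin N$ by Lemma~\ref{lem:replace}. So (fresh) holds. Finally, obtain $Q_j$ from $Q_{j-1}$ by adding the bases of the $t$ entries of $\bar a$.
\end{proof}

\begin{claim}\label{cl:prob}
Each descent is followed with probability at most $\big((t+1)^tm^{-g}\big)^k$.
\end{claim}
\begin{proof}
Let $L_j$ be the set of all labellings, surjective or not, that follow the first $j$ steps. It suffices to prove $\Pr[L_j]\leq(t+1)^tm^{-g}\Pr[L_{j-1}]$. Let $(q,\bar a,\bar a')$ be the $j$-th step. We define a map $\lambda\mapsto\mu$ on $L_j$.

Given $\lambda\in L_j$, take a term $(\bar v,q)$ of $F$ with $\lambda(\bar v)=\bar a$, and let $I=\{v_i\mid a_i\neq a'_i\}$. For $J\subseteq I$, obtain $\lambda_J$ from $\lambda$ by changing the label of each $v_i\in J$ to $a'_i$. Then $\lambda_I$ hits $(q,\bar a')$ and $\lambda_\emptyset$ does not. Choose an inclusion-minimal $J$ such that $\lambda_J$ hits $(q,\bar a')$, and put $\mu=\lambda_J$. The map has three properties.
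\begin{enumerate}
\item $\mu\in L_{j-1}$. By (fresh), each label in an earlier step has the same preimage under $\lambda$ and $\mu$, and these preimages determine whether the earlier steps are followed.
\item $\Pr[\mu]\geq m^g\Pr[\lambda]$. This follows from (cheap), as $J\neq\emptyset$.
\item Each $\mu$ is the image of at most $(t+1)^t$ labellings. To see this, fix a term $(\bar u,q)$ of $F$ with $\mu(\bar u)=\bar a'$, chosen from $\mu$ alone. Let $\lambda$ be any labelling sent to $\mu$, let $J$ be its chosen set, and let $J'$ consist of the elements of $J$ that occur in $\bar u$. Then $\lambda_{J'}(\bar u)=\mu(\bar u)=\bar a'$, so $J'=J$ by minimality. Thus $\lambda$ agrees with $\mu$ outside $\bar u$. At each of the $t$ entries of $\bar u$, it either agrees with $\mu$ or takes one of the values $a_1,\dots,a_t$.
\end{enumerate}
Summing the second property over $\lambda\in L_j$ and using the other two gives the required inequality.
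\end{proof}

We can now finish the proof of Lemma~\ref{lem:switch}. By~\eqref{eq:labels} there are at most $(2^\beta m^{2ts})^k$ descents. By Claims~\ref{cl:descent} and~\ref{cl:prob} and the choice of $g$, the probability that $\lambda$ is surjective and $F\circ\Phi_\lambda$ is not $t'$-local is at most
\[
\big(2^\beta(t+1)^tm^{-2}\big)^k\leq m^{-k}
\]
for large $m$. Since $n<(m+1)^\alpha\leq m^{2\alpha}$, we have $|\mathcal F|\leq m^{2\alpha c}=m^{k-1}$. By~\eqref{eq:onto}, with probability at least $1-1/m-m^s\exp(-m)$ the labelling is surjective and $\Phi_\lambda$ works for all $F\in\mathcal F$. This is positive for large $m$.\qed

\subsection{Constructing the Separator}

Applying the switching lemma once per layer makes the whole circuit local.

\begin{lemma}\label{lem:iterate}
For all $c,d\geq1$ there is $t$, bounded by a tower of exponentials of height $O(d)$ with $c$ on top, such that the following holds for every $m_0$ and all sufficiently large $n$. For every circuit on $\Str([n])$ of depth at most $d$ and size at most $n^c$ there are $m\geq m_0$ and $\Psi:\Str([m])\to\Str([n])$ such that $\Psi(A)\heq A$ for all $A$, and $f\circ\Psi$ is $t$-local for every function $f$ computed at a node.
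\end{lemma}
\begin{proof}
For $i=0,\dots,d$ we define numbers $n_i,c_i,t_i$ and a map $\Psi_i:\Str([n_i])\to\Str([n])$ with three properties: $\Psi_i(A)\heq A$ for all $A$, the circuit has at most $n_i^{c_i}$ nodes, and $f\circ\Psi_i$ is $t_i$-local for every node $f$ of depth at most $i$. Start with $n_0=n$, $c_0=c$, $t_0=\rho$ and the identity map.

Suppose stage $i$ is complete, and let $f$ have depth at most $i+1$. Then $f\circ\Psi_i$ or its negation is a disjunction of $t_i$-local functions, with a single disjunct if the depth is at most $i$. Apply Lemma~\ref{lem:switch} with $t_i,c_i,n_i$ to these disjunctions, obtaining $\alpha$, $t'$ and $\Phi$. Put
\[
n_{i+1}=\lfloor n_i^{1/\alpha}\rfloor,\qquad c_{i+1}=2\alpha c_i,\qquad t_{i+1}=t',\qquad\Psi_{i+1}=\Psi_i\circ\Phi.
\]
The numbers $c_i,t_i$ and the exponents $\alpha$ do not depend on $n$. So every $n_i$ tends to infinity with $n$, and all $d$ applications are legitimate for large $n$. Take $t=t_d$, $m=n_d$ and $\Psi=\Psi_d$. By~\eqref{eq:s} and~\eqref{eq:params}, $\max(c_{i+1},t_{i+1})$ is at most doubly exponential in a polynomial of $\max(c_i,t_i)$. This gives the bound on $t$.
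\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell$ be the number $t$ from Lemma~\ref{lem:iterate}. By Lemma~\ref{lem:char} it suffices to derive a contradiction from $X\in\U$, $Y\in\D$ and $X\equiv_tY$. Put $m_0=|X|+|Y|+t$, take a separating circuit for a sufficiently large $n$, and let $f$ be its output. Lemma~\ref{lem:iterate} gives $m\geq m_0$ and $\Psi$ such that $f\circ\Psi$ is $t$-local, say with parameter set $Q$.

Let $A,B\in\Str([m])$ consist of a copy of $X$ and a copy of $Y$, respectively, placed outside $Q$, with no further facts. Then $A\heq X$ and $B\heq Y$. A CQ with a parameter from $Q$ in one of its atoms is false in both structures. Hence $A\equiv_t^QB$, and so $f(\Psi(A))=f(\Psi(B))$. But $\Psi(A)\heq X$ lies in $\U$ and $\Psi(B)\heq Y$ lies in $\D$, so the circuit accepts the first and rejects the second.
\end{proof}

\section{Separators with a Threshold Gate}

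Lemma~\ref{lem:iterate} simplifies all nodes simultaneously, which allows a more powerful output gate. A circuit \emph{with a threshold gate on top} has a real weight $\gamma_f$ for each node $f$ and a real threshold $\gamma$. It accepts $B$ iff $\sum_f\gamma_ff(B)\geq\gamma$. There is no bound on the weights.

\begin{theorem}\label{thm:threshold}
Theorem~\ref{thm:main} also holds for circuits with a threshold gate on top.
\end{theorem}
\begin{proof}
Take $t$ from Lemma~\ref{lem:iterate}, and let $\ell$ be the corresponding $s$ from~\eqref{eq:s}. Suppose $X\in\U$, $Y\in\D$ and $X\equiv_sY$. Constant functions are local. So Lemma~\ref{lem:iterate} gives, for infinitely many $m$, a real linear combination $h_m$ of $t$-local functions on $\Str([m])$ such that
\begin{equation}\label{eq:sign}
h_m(A)\geq0\ \text{ if }A\heq X,\qquad h_m(A)<0\ \text{ if }A\heq Y.
\end{equation}
We consider only large $m$.

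We first symmetrize, following Minsky and Papert~\cite{MP}. Each $t$-local function is a function of $\tp(A,\bar v)$ for a single tuple $\bar v$ of distinct elements. Averaging $h_m$ over all permutations of $[m]$ preserves~\eqref{eq:sign} and brings it into the form
\[
h_m(A)=\sum_{\bar v}H_m(\tp(A,\bar v)),
\]
where $H_m$ is a real function on types and $\bar v$ ranges over all tuples of $t$ distinct elements. Permuting the entries of $\bar v$ only renames the free variables in its type. After averaging $H_m$ over these renamings, which does not change the sum, $H_m$ is invariant under them.

Let $K$ be the disjoint union of all structures with at most $s$ elements that map to $X$, one for each isomorphism type. As $X\equiv_sY$, the same structures map to $Y$. So $X'=X\sqcup K\heq X$ and $Y'=Y\sqcup K\heq Y$. Let $\Gamma$ be the set of types of $t$-tuples in $K$. We need two observations, stated for $X'$ and equally true for $Y'$.
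\begin{enumerate}
\item A tuple from $K$ has the same type in $K$ as in $X'$. Indeed, the witnesses of a CQ that lie in $X$ induce a structure with at most $t$ elements, and can be moved to its copy in $K$.
\item The type of any tuple $\bar a$ in $X'$ belongs to $\Gamma$. The substructure $P$ given by (T2) maps to $X$, and so has a copy among the summands of $K$. There is a homomorphism $K\to X'$ that maps this copy back to $P$ and the other summands into $X$. By (T1), the copy of $\bar a$ has type $\tp(X',\bar a)$ in $K$.
\end{enumerate}

By (T3), blow-ups of $X'$ and $Y'$ realize only types in $\Gamma$. By~\eqref{eq:sign}, $H_m$ therefore does not vanish on all of $\Gamma$. Scale it by a positive factor so that $\max_{q\in\Gamma}|H_m(q)|=1$. Along a subsequence, the restrictions of $H_m$ to the finite set $\Gamma$ converge to some $H\neq0$. Consider the homogeneous polynomial
\[
\pi(p)=\sum_{\bar z\in K^t}H(\tp(K,\bar z))\,p_{z_1}\cdots p_{z_t}
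\]
in variables $p_z$, $z\in K$.

Fix a probability vector $p$ with positive entries. For large $m$, let $A_m\in\Str([m])$ be a blow-up of $X'$ in which each element of $X$ has one preimage and each $z\in K$ has $p_zm+o(m)$ preimages. By (T3) and the first observation, $m^{-t}h_m(A_m)$ tends to $\pi(p)$ along the subsequence. So $\pi(p)\geq0$ by~\eqref{eq:sign}. The same argument with $Y'$ gives $\pi(p)\leq0$. By homogeneity $\pi$ vanishes on all positive vectors, and so is the zero polynomial. Since $H$ is invariant under renaming variables, the coefficient of $p_{z_1}\cdots p_{z_t}$ in $\pi$ is a positive multiple of $H(\tp(K,\bar z))$. Hence $H=0$, a contradiction. Lemma~\ref{lem:char} completes the proof.
\end{proof}

\section{Query Size: A Lower Bound}

The tower in Theorem~\ref{thm:main} must have height $\Omega(d)$, already for $c=3$ and without a promise. We use the familiar encoding of nested sets by trees, which also underlies the non-elementary succinctness results in~\cite{DGKS,Ros08}. Let $\tow(0)=1$ and $\tow(h+1)=2^{\tow(h)}$.

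\begin{theorem}\label{thm:lower}
Let $\sigma$ consist of a binary symbol $E$ and eight unary symbols. For every $h$ there is a class $\U$, closed under homomorphisms, that is decided for all large $n$ by circuits of depth $3h+4$ and size at most $n^3$, but is not defined by any Boolean combination of $\tow(h)$-CQs.
\end{theorem}
\begin{proof}
We define sets $\T_j$ of rooted trees of height $j$, with $E$-edges directed away from the root. The set $\T_0$ consists of the eight one-element structures with a single unary fact. Given $\T_j$, split it into pairs. For each way of choosing one tree from every pair, $\T_{j+1}$ contains a tree whose root has exactly the chosen trees as child subtrees. Thus $|\T_{j+1}|=2^{|\T_j|/2}$, and $|\T_j|\geq4\tow(j)+4$ by induction. There is no root-preserving homomorphism between distinct members of $\T_j$. This is clear for $j=0$. For $j+1$, such a homomorphism would by induction force an inclusion between two distinct sets of child subtrees of equal size.

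Let $X$ have a root with all members of $\T_h$ as child subtrees, and let $\U=\{A\mid X\to A\}$. A tree of positive height maps to $A$ with its root at $v$ iff for each child subtree there is $u$ such that $E(v,u)$ holds and the subtree maps to $A$ with its root at $u$. This takes three layers of gates per level, and one more layer chooses the image of the root. The resulting circuit has depth $3h+4$ and, for fixed $h$, size $O(n^2)$.

Let $Y$ be the disjoint union of all trees obtained from $X$ by deleting one child subtree of the root. A homomorphism $X\to Y$ would go into one of these trees. It would preserve the root, which is the only element starting a directed path of length $h+1$. It would therefore map the deleted subtree to a different member of $\T_h$, preserving the root. So $Y\notin\U$. On the other hand $Y\to X$, and the witnesses of a $\tow(h)$-CQ in $X$ miss some child subtree. Hence $X\equiv_{\tow(h)}Y$, and Lemma~\ref{lem:char} applies.
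\end{proof}

\section{Promise Constraint Satisfaction}

Let $A\to B$. A circuit family or a sentence \emph{solves} $\PCSP(A,B)$ if it accepts every $X$ with $X\to A$ and rejects every $X$ with $X\not\to B$. A structure $C$ has \emph{finite duality} if there is a finite set $\mathcal O$ of structures such that, for all $X$, we have $X\to C$ iff no member of $\mathcal O$ maps to $X$.

For condition (4) of Theorem~\ref{thm:pcsp} we use two known results. A structure is a \emph{forest} if the multigraph that joins each fact to its entries, with multiplicities, is acyclic. A \emph{tree} is a connected forest.
\begin{description}
\item[(sparse)] For all finite $X,B$ with $X\not\to B$ and all $\ell$, there is a finite $X'$ with $X'\to X$ and $X'\not\to B$ all of whose substructures with at most $\ell$ elements are forests~\cite{FV}.
\item[(dual)] For every tree $T$ with at least one fact there is a finite $D_T$ such that, for all $X$, we have $X\to D_T$ iff $T\not\to X$~\cite{NT}.
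\end{description}

\begin{proof}[Proof of Theorem~\ref{thm:pcsp}]
$(1)\Rightarrow(3)$. The class $\U=\{X\mid X\not\to B\}$ is closed under homomorphisms, and $\D=\{X\mid X\to A\}$ is closed under homomorphic equivalence. The negated circuits separate $\U,\D$. By Theorem~\ref{thm:main}, so does a union of CQs. Let $\ell\geq1$ bound the number of variables in each of its disjuncts. If $X\not\to B$, then $X$ satisfies a disjunct, and so does a substructure of $X$ with at most $\ell$ elements. That substructure is not in $\D$, that is, it does not map to $A$.

$(3)\Rightarrow(2)\Rightarrow(1)$. A universal FO sentence expresses that all substructures with at most $\ell$ elements map to $A$, and by (3) it solves the problem. Every FO sentence can be evaluated in \AC.

$(3)\Rightarrow(4)$. We include an argument for completeness; see~\cite{Mottet}. Let $\mathcal O$ contain, up to isomorphism, the trees with at most $\ell$ elements that do not map to $A$. Each of them has a fact. Let $C$ be the direct product of the $D_T$ with $T\in\mathcal O$, where the empty product has one element and all facts. By (dual), $X\to C$ iff no member of $\mathcal O$ maps to $X$. So $C$ has finite duality and $A\to C$.

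Suppose $C\not\to B$, and let $X'\to C$ be given by (sparse). By (3), some substructure of $X'$ with at most $\ell$ elements does not map to $A$. It is a forest, so one of its components is in $\mathcal O$. This component maps to $C$, which is impossible since $C\to C$.

$(4)\Rightarrow(2)$. By finite duality an FO sentence expresses $X\to C$, and this sentence solves $\PCSP(A,B)$.
\end{proof}

The proof that (1), (2) and (3) are equivalent does not use the finiteness of $A$ or $B$, so this equivalence holds for all infinite templates over a finite signature as well. By Theorem~\ref{thm:threshold}, the circuits in (1) may also have a threshold gate on top.

\section{Discussion}

For classes closed under homomorphic equivalence, polynomial-size circuits of constant depth separate nothing that Boolean combinations of conjunctive queries do not. In particular, to show that a promise CSP is not in \AC\ it is enough to exhibit no-instances that are satisfiable on all small substructures. We end with two directions in which our proof stops.

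\subparagraph*{Stronger Circuits.}
We do not know whether Theorem~\ref{thm:main} holds when parity gates are allowed throughout the circuit. The encoding in Claim~\ref{cl:prob} relies on a single satisfied term deciding a gate. Since $\ell$ depends only on $c$, $d$ and the signature, such an extension would show that, at each fixed depth, these circuits cannot solve $k$-clique for all $k$ with one fixed exponent in the size.

\subparagraph*{Other Measures of the Separator.}
Theorem~\ref{thm:lower} concerns the number of quantified variables in a conjunctive query. Its examples have existential-positive definitions of quantifier rank $h+2$, so it says nothing about rank. Without a promise, much better bounds on the rank are available~\cite{Ros17,Ros25}. We leave open whether a separator given by circuits of depth $d$ and size $n^c$ can always be replaced by one whose quantifier rank is elementary in $c$ and $d$.

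\end{document}
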